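# Diagonally F-split varieties vs. log terminal singularities and log Fano varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

Hara and Watanabe [HW] proved that a $\mathbb Q$-Gorenstein singularity in characteristic zero is log terminal if it is of strongly F-regular type. In their Problem 5.3.1 they asked what happens without the $\mathbb Q$-Gorenstein hypothesis. The expected answer is that the singularity is of *klt type*, that is, klt for a suitable boundary. The projective form, due to Schwede and Smith [SS], predicts that a variety of globally F-regular type is of Fano type.

The projective form is known for surfaces [O], [GT] and for Mori dream spaces [GOST]. The local form is known when the anticanonical algebra is finitely generated [CEMS]. Recently Ajit and Apsley [AA] proved it under the assumption that the F-signatures of the reductions are bounded away from zero. The difficulty in general is that nothing is known to be uniform in $p$.

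We do not settle the problem in general. We settle it, locally and globally and in every dimension, when the Frobenius splittings are *diagonal* in the sense of Ramanathan [R]. This is a condition on each reduction separately, and we assume neither finite generation nor any uniformity in $p$.

**Theorem.** *Let $X$ be a normal affine or projective variety in characteristic zero, whose reductions are diagonally F-split for a dense set of primes. Then $X$ is of klt type, and if $X$ is projective it is of Fano type. For any $\varepsilon<1/2$ the boundary can be chosen with all log discrepancies at least $\varepsilon$. In each dimension, the projective varieties with this property form a bounded family.*

The uniformity comes from an inequality which hol\ds in every positive characteristic (Theorem 2.3). If $X$ is diagonally F-split, $E$ is a divisor over $X$, and $h\neq0$ vanishes at a point $x$ of the center of $E$, then
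$$\operatorname{ord}_E(h)\le \bigl(4\operatorname{ord}_x(h)-2\bigr)\,A_X(E),$$
where $A_X(E)$ is the log discrepancy. This is an Izumi inequality whose constant does not depend on $X$, on $\dim X$ or on $p$. The same argument shows that a diagonal splitting alone forces strong F-regularity of the local rings (Corollary 2.2). In Section 4 we also bound local volumes and multiplicities, and show that each dimension has only finitely many diagonally F-split complete toric varieties.

Our starting point is to factor a splitting of $X\times X$ through maps on $X$. This idea is taken from Smolkin's work on subadditivity of test ideals [Sm1], [Sm2]; see also [CS]. Lemma 3.2 is an elementary form of the uniform global generation of test ideals (cf. [M]).

Throughout, varieties are geometrically integral over a perfect field and have dimension $n\ge1$. In characteristic zero the ground field is algebraically closed.

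## 1. Preliminaries

In characteristic $p>0$, the letter $q$ denotes a power $p^e$ with $e\ge1$, and we identify $F^e_*\mathcal O_X$ with $\mathcal O_X^{1/q}$.

**Definition 1.1.** (1) ([R], [BK, §1.5]) A variety $X$ over a perfect field $k$ of characteristic $p$ is *diagonally F-split* if there is an $\mathcal O_{X\times X}$-linear map $\phi\colon\mathcal O_{X\times X}^{1/p}\to\mathcal O_{X\times X}$ with $\phi(1)=1$ and $\phi(I^{1/p})\subseteq I$, where $I$ is the ideal of the diagonal.

(2) Let $X$ be a variety in characteristic zero, spread out over a finitely generated $\mathbb Z$-algebra $S$. We say that $X$ is of *diagonally F-split type* if the fiber $X_\mu$ is diagonally F-split for a dense set of closed points $\mu\in\operatorname{Spec}S$.

*Remark 1.2.* The existence of $\phi$ is a problem of linear algebra, so it is unaffected by finite extensions of $k$. Hence we may enlarge $S$ in (2). Examples include flag varieties [R], the toric varieties described by Payne [P], and determinantal rings [Sm2]. Many of these are not $\mathbb Q$-Gorenstein.

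**Notation 1.3.** For a point $x\in X$ and $0\ne h\in\mathcal O_{X,x}$, let $\operatorname{ord}_x(h)$ be the largest $d$ with $h\in\mathfrak m_x^d$.

Let $X$ be normal with function field $L$. For a Weil divisor $D$ put
$$H^0(D)=\{f\in L^\times\mid \operatorname{div}f+D\ge0\}\cup\{0\}.$$
Let $E$ be a prime divisor on a normal variety proper and birational over $X$, and let $v=\operatorname{ord}_E$. We write $A_{X,\Delta}(E)$ for the log discrepancy of a pair $(X,\Delta)$ along $E$, and set
$$A_X(E)=\sup\{A_{X,\Delta}(E)\mid \Delta\ge0,\ K_X+\Delta\sim_{\mathbb Q}0\}.$$
For affine $X$ this is the log discrepancy of de Fernex and Hacon [dFH]. For projective $X$ it is a global invariant.

Choose $t_1,\dots,t_n\in L$ such that $v(t_1)=1$ and $t_2,\dots,t_n$ are units at $E$ whose residues form a separating transcendence basis of $k(E)$. The form $\tau=d\log t_1\wedge\dots\wedge d\log t_n$ has a simple pole along $E$. Put $K=\operatorname{div}_X\tau$. The boundaries above are the divisors $\frac1l\operatorname{div}g-K$ with $0\ne g\in H^0(-lK)$, so
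$$A_X(E)=\sup\{-v(g)/l\mid l\ge1,\ 0\ne g\in H^0(-lK)\}.\tag{1.3.1}$$

**1.4. The trace of Frobenius.** Keep this notation in characteristic $p$. Each $f\in L$ has a unique expansion $f=\sum_\alpha f_\alpha^{\,q}t^\alpha$ with $0\le\alpha_i<q$. The residues of $t_2,\dots,t_n$ form a $p$-basis of $k(E)$, and therefore
$$v(f)=\min_\alpha\{q\,v(f_\alpha)+\alpha_1\}.\tag{1.4.1}$$
Put $\psi_q(f)=f_0$, so that $f_\alpha=\psi_q(t^{-\alpha}f)$. The map $f\tau\mapsto\psi_q(f)\tau$ is the iterated Cartier operator [BK, §1.3]. Hence, for every Weil divisor $D$,
$$\psi_q\bigl(H^0(K+qD)\bigr)\subseteq H^0(K+D).\tag{1.4.2}$$
By duality, every $\chi\in\operatorname{Hom}(\mathcal O_X^{1/q},\mathcal O_X)$ has the form $\chi(f^{1/q})=\psi_q(gf)$ with $g\in H^0((1-q)K)$. Together with (1.3.1) and (1.4.1), this gives
$$q\,v\bigl(\chi(f^{1/q})\bigr)\ge v(f)-(q-1)A_X(E)\qquad(f\in L^\times).\tag{1.4.3}$$
Taking $f=1$ shows that $A_X(E)\ge0$ when $X$ is F-split. This is the F-pure case of [HW, Theorem 3.3].

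## 2. Diagonal Splittings and Discrepancies

In this section $k$ is a perfect field of characteristic $p>0$.

**Proposition 2.1.** *Let $X$ be a diagonally F-split variety and fix $q$.*

1. *Let $x\in X$ and $0\ne h\in\mathcal O_{X,x}$. There are $\chi\in\operatorname{Hom}(\mathcal O_X^{1/q},\mathcal O_X)$ and an integer $b\ge(q-1)/2$ such that $\chi(h^{b/q})\neq0$ and*
$$\operatorname{ord}_x\chi(h^{b/q})\le\tfrac12\operatorname{ord}_x(h).$$
2. *$\dim_k\operatorname{Hom}(\mathcal O_X^{1/q},\mathcal O_X)\ge q^n$.*

*Proof.* Iterating $\phi$ gives a splitting $\phi_q\colon\mathcal O^{1/q}_{X\times X}\to\mathcal O_{X\times X}$ compatible with the diagonal. It induces a splitting $\bar\phi\colon\mathcal O_X^{1/q}\to\mathcal O_X$ there.

Since $k$ is perfect, $\mathcal O^{1/q}_{X\times X}=\mathcal O_X^{1/q}\boxtimes\mathcal O_X^{1/q}$. By the Künneth formula we may write $\phi_q=\sum_{i=1}^r\chi_i\boxtimes\chi_i'$, where $\chi_i,\chi_i'\in\operatorname{Hom}(\mathcal O_X^{1/q},\mathcal O_X)$ and the $\chi_i$ are linearly independent over $k$. Restricting to the diagonal, we obtain
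$$\bar\phi\bigl((fg)^{1/q}\bigr)=\sum_{i=1}^r\chi_i(f^{1/q})\,\chi_i'(g^{1/q})\qquad(f,g\in L).\tag{2.1.1}$$

(1) Put $a=\lfloor q/2\rfloor$. As $\bar\phi(h)=h$, formula (2.1.1) gives
$$h=\sum_i\chi_i(h^{a/q})\,\chi'_i(h^{(q-a)/q}),$$
and all factors lie in $\mathcal O_{X,x}$. Some summand has order at most $\operatorname{ord}_x(h)$. One of its two factors then has order at most $\frac12\operatorname{ord}_x(h)$. Both $a$ and $q-a$ are at least $(q-1)/2$.

(2) The left side of (2.1.1) is an $L$-bilinear form on $L^{1/q}$. It is nondegenerate, because $L^{1/q}$ is a field and $\bar\phi\ne0$. So its rank is $q^n$, while the right side has rank at most $r$. $\square$

**Corollary 2.2.** *The local rings of a diagonally F-split variety are strongly F-regular. In particular they are normal and Cohen–Macaulay.*

*Proof.* We may assume $X=\operatorname{Spec}R$. The big test ideal $J$ of $R$ is nonzero, defines the locus where $R$ is not strongly F-regular, and satisfies $\chi(J^{1/q})\subseteq J$ for all $\chi$. It is radical since $R$ is F-split.

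Suppose $J\ne R$, and let $\mathfrak p$ be a minimal prime of $J$. Then $JR_{\mathfrak p}=\mathfrak pR_{\mathfrak p}\neq0$. Choose $h\in R_{\mathfrak p}$ of order one. By Proposition 2.1(1), some $\chi(h^{b/q})$ with $b\ge1$ is a unit. But it lies in $JR_{\mathfrak p}$, a contradiction. $\square$

**Theorem 2.3.** *Let $X$ be a diagonally F-split variety, $E$ a prime divisor over $X$, and $x$ a point of the center of $E$. Then*
$$\operatorname{ord}_E(h)\le\bigl(4\operatorname{ord}_x(h)-2\bigr)A_X(E)\qquad\text{for all }0\ne h\in\mathfrak m_x.$$
*In particular $A_X(E)\ge1/2$.*

*Proof.* Put $A=A_X(E)\ge0$, which we may assume finite. We use induction on $d=\operatorname{ord}_x(h)$. For each $q$ take $\chi$ and $b$ as in Proposition 2.1(1), and put $h'=\chi(h^{b/q})$. We claim that
$$v(h')\le(2d-2)A.$$
If $h'$ is a unit at $x$, then $v(h')=0$; this covers the case $d=1$. Otherwise $1\le\operatorname{ord}_x(h')\le d/2$, and the claim follows from the induction hypothesis.

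Now (1.4.3) gives
$$\tfrac{q-1}{2}\,v(h)\le b\,v(h)\le q\,v(h')+(q-1)A\le q(2d-1)A.$$
Letting $q\to\infty$, we get $v(h)\le(4d-2)A$.

For the last assertion, let $x$ be the generic point of the center and let $h$ have order one. Then $v(h)\ge1$. $\square$

**Example 2.4.** Equality can hold in Theorem 2.3. Let $p$ be odd, let $M=\{u\in\mathbb Z^2\mid u_1+u_2\text{ is even}\}$, and let
$$R=k[M\cap\mathbb N^2]=k[z_1^2,z_1z_2,z_2^2].$$
Each class in $\frac1pM/M$ has a representative in the open square $(-1,1)^2$. Let $r(u)$ be the chosen representative of the class of $u/p$, with $r(0)=0$. Following [P], send $(z^u\otimes z^{u'})^{1/p}$ to $z^{u/p-r(u)}\otimes z^{u'/p+r(u)}$ if $u+u'\in pM$, and to $0$ otherwise. This is a diagonal splitting of $X=\operatorname{Spec}R$.

For $h=z_1^2$ and the line $E=\{h=0\}$ on $X$, we have $\operatorname{ord}_E(h)=2$ and $A_X(E)=1$, while $h$ has order one at the vertex.

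## 3. Main Theorem

**Definition 3.1.** A normal affine variety $X$ is of *klt type* if $(X,\Delta)$ is klt for some effective $\mathbb Q$-divisor $\Delta$. A normal projective variety is of *Fano type* if $\Delta$ can moreover be chosen with $-(K_X+\Delta)$ ample. A pair is *$\varepsilon$-lc* if all its log discrepancies are at least $\varepsilon$.

The sections which compute $A_X(E)$ in characteristic $p$ have unbounded degree, and they need not lift to characteristic zero. The next lemma replaces them by sections of a fixed degree. In the notation of 1.3, put
$$G=K_++\sum_{i=1}^n(t_i)_0,$$
where $K_+$ is the positive part of $K$ and $(t_i)_0$ is the divisor of zeros of $t_i$ on $X$.

**Lemma 3.2.** *Let $X$ be normal of characteristic $p$, and let $H$ be an effective Weil divisor. Let $0\ne g\in H^0(-lK-jH)$, where $l\ge1$ and $j\ge0$. Then for every $m\ge1$ there is*
$$0\ne f\in H^0\bigl(-mK+G-\lfloor mj/l\rfloor H\bigr).$$
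*If $v(g)\le0$, we can choose $f$ with $v(f)\le\frac ml\,v(g)$.*

*Proof.* Take $q\ge l$ and write $q(m+1)-1=rl+\rho$ with $0\le\rho<l$. Then $r/q\ge m/l$, and
$$-rlK=K-q(m+1)K+\rho K\le K+q\bigl(-(m+1)K+K_+\bigr).$$
Hence, for $0\le\alpha_i<q$,
$$t^{-\alpha}g^r\in H^0\Bigl(K+q\bigl(-(m+1)K+G-\lfloor mj/l\rfloor H\bigr)\Bigr).$$
By (1.4.2), every coefficient $(g^r)_\alpha$ lies in the required space. By (1.4.1), one of them is nonzero with value at most $r\,v(g)/q$. $\square$

**Theorem 3.3.** *Let $X$ be a normal affine or projective variety in characteristic zero, of diagonally F-split type.*

1. *For every $\gamma>1$ there is an effective $\mathbb Q$-divisor $\Delta$ with $K_X+\Delta\sim_{\mathbb Q}0$ such that*
$$\operatorname{ord}_E(h)\le\gamma\bigl(4\operatorname{ord}_x(h)-2\bigr)A_{X,\Delta}(E)$$
*for all prime divisors $E$ over $X$, all points $x$ of the center of $E$, and all $0\ne h\in\mathfrak m_x$. In particular $(X,\Delta)$ is $\frac1{2\gamma}$-lc.*
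2. *If $X$ is projective, then for every $0<\varepsilon<1/2$ there is an effective $\mathbb Q$-divisor $B$ such that $(X,B)$ is $\varepsilon$-lc and $-(K_X+B)$ is ample.*

*Proof.* Given finitely many data on $X$, we enlarge $S$ so that they are defined over it. The following standard facts then hold for all closed points $\mu$ in a dense open subset of $\operatorname{Spec}S$, which depends on the data.

- The fiber $X_\mu$ is normal. A given divisor $E$ and functions $t_i$ as in 1.3 reduce to data of the same kind, and $K$ and $G$ reduce to the corresponding divisors.
- The divisor, the value along $E$, and the order at a given point, of a given function, are preserved.
- For a given Weil divisor $D$, the reductions of a finite set of generators of the $H^0(\mathcal O_X)$-module $H^0(X,D)$ generate $H^0(X_\mu,D_\mu)$.

These have the following consequence.

$(*)$ *For fixed $D$ and general $\mu$, if $0\ne f\in H^0(X_\mu,D_\mu)$, then there is $0\ne f'\in H^0(X,D)$ with $v(f')\le v(f)$.*

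Indeed, one of the generators will do. Note also that every dense open subset contains a point $\mu$ with $X_\mu$ diagonally F-split. The proof has five steps.

**(1)** *If $X$ is projective, then $-K_X$ is big.*

Fix any $E$, and hence $K$ and $G$. Choose a very ample effective divisor $H$ and an effective Weil divisor $D\sim H+K$ having no common component with $H$. Put $\delta=1/(2H^n)$. Let $\mu$ be general with $X_\mu$ diagonally F-split, and set $l=q-1$ and $j=\lceil\delta l\rceil$.

On $X_\mu$, multiplication by the $l$-th power of the section defining $D$ embeds $H^0(-lK)$ in $H^0(lH)$. The image has dimension at least $q^n$, by Proposition 2.1(2) and 1.4. The subspace $H^0((l-j)H)$ has codimension
$$\frac{H^n}{n!}\bigl(1-(1-\delta)^n\bigr)q^n+O(q^{n-1})\le\tfrac12q^n+O(q^{n-1}).$$
So the two subspaces meet nontrivially for $q\gg0$. Since $D$ and $H$ have no common component, we get $H^0(X_\mu,-lK-jH)\ne0$.

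Lemma 3.2 now gives $H^0(X_\mu,-mK+G-\lfloor m\delta\rfloor H)\ne0$ for every $m$. Fix $m$ so large that $(\lfloor m\delta\rfloor-1)H-G$ is linearly equivalent to an effective divisor on $X$. This choice is independent of $\mu$. By $(*)$ we obtain $H^0(X,-mK-H)\neq0$.

**(2)** *For all $E$, $x$ and $h$ as in the statement,*
$$v(h)\le\bigl(4\operatorname{ord}_x(h)-2\bigr)A_X(E).\tag{3.3.1}$$

Suppose first that $v(h)>0$, and take $0<\lambda<v(h)/(4\operatorname{ord}_x(h)-2)$. Fix $m\ge1$, and let $\mu$ be general with $X_\mu$ diagonally F-split.

By Theorem 2.3 and (1.3.1), there is $0\ne g\in H^0(X_\mu,-lK)$, for some $l$, with $v(g)\le-l\lambda$. Lemma 3.2 with $j=0$, followed by $(*)$, gives
$$0\neq f_m\in H^0(X,-mK+G),\qquad v(f_m)\le-m\lambda.$$

There is a nonzero $u\in H^0(X,-m_0K-G)$ for some $m_0\geq1$. This is clear if $X$ is affine, and follows from step (1) if $X$ is projective. Then $uf_m\in H^0(X,-(m+m_0)K)$, so
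$$A_X(E)\ge\frac{m\lambda-v(u)}{m+m_0}.$$
Letting $m\to\infty$ gives $A_X(E)\geq\lambda$, which proves (3.3.1) when $v(h)>0$.

As in Theorem 2.3, it follows that $A_X(E)\ge1/2$ for every $E$. So (3.3.1) also holds when $v(h)=0$.

**(3)** We show that the supremum defining $A_X(E)$ is approached uniformly in $E$.

Let $\pi\colon W\to X$ be a projective resolution. From now on, all canonical divisors are those of one fixed rational $n$-form. For $0\ne g\in H^0(X,-mK_X)$ put $\Delta_g=\frac1m\operatorname{div}g-K_X$, and let
$$A_m(E)=\max_g A_{X,\Delta_g}(E).$$

Choose an effective Cartier divisor $C\ge-K_X$. Let $N$ be the divisor on $W$ with $\pi_*N=-K_X$ whose exceptional part is that of $\pi^*C$. Then $H^0(W,mN)=H^0(X,-mK_X)$ for all $m\geq 1$. If $\mathfrak b_m$ denotes the base ideal of $|mN|$, we have
$$A_m(E)=A_{W,0}(E)+v(K_W+N)-\tfrac1m\,v(\mathfrak b_m).$$
The same formula gives $A_X(E)$, with $\sigma=\inf_m v(\mathfrak b_m)/m$ in place of $v(\mathfrak b_m)/m$.

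We use two properties of the asymptotic multiplier ideals $\mathcal J_i=\mathcal J(\|iN\|)$; see [L, §§11.1–11.2]. If $X$ is projective they apply because $N$ is big. If $X$ is affine we use their relative forms over $X$.

- For $r\ge1$ we have $\mathfrak b_{ri}\subseteq\mathcal J_{ri}\subseteq\mathcal J_i^{\,r}$. Hence $v(\mathcal J_i)\le i\sigma$.
- If $P$ is very ample on $W$, then $\mathcal O_W(K_W+(n+1)P+iN)\otimes\mathcal J_i$ is globally generated.

Choose $m_1\ge1$ and an effective divisor $D_1\sim m_1N-K_W-(n+1)P$. For $m>m_1$, the second property gives $\mathfrak b_m\supseteq\mathcal O_W(-D_1)\,\mathcal J_{m-m_1}$. The first then gives $v(\mathfrak b_m)\le v(D_1)+m\sigma$. Choose an effective Cartier divisor $Z$ on $X$ with $\pi^*Z\ge D_1$. Then
$$A_m(E)\ge A_X(E)-\tfrac1m\,v(Z)\qquad\text{for all }E\text{ and all }m>m_1.$$

At a closed point, the order of a local equation of $Z$ is at most the multiplicity of $Z$. That multiplicity is at most the degree $d$ of the closure of the cycle $Z$ in a projective embedding. Applying (3.3.1) at a closed point of the center of $E$, we get $v(Z)\le4d\,A_X(E)$. Therefore
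$$A_m(E)\ge\Bigl(1-\frac{4d}m\Bigr)A_X(E)\qquad\text{for all }E\text{ and all }m>m_1.\tag{3.3.2}$$

**(4)** Fix $m>\max\{m_1,4d\}$, so that $A_m(E)>0$ for all $E$. Let $\rho\colon Y\to W$ be a log resolution with $\mathfrak b_m\mathcal O_Y=\mathcal O_Y(-F)$, such that
$$\Gamma=\tfrac1mF-\rho^*N-K_Y$$
is supported on a reduced simple normal crossing divisor $\Sigma$. Then $A_{Y,\Gamma}(E)=A_m(E)$ for all $E$. In particular $\Gamma\le\Sigma$.

Let $g$ be a general element of a finite-dimensional space of generators of $H^0(W,mN)$. Its divisor as a section of $m\rho^*N$ is $F+M$. By Bertini's theorem, $\Sigma+M$ is reduced with simple normal crossings. So $(Y,\Sigma+M)$ is log canonical, and
$$v(M)\le A_{Y,\Sigma}(E)\le A_m(E).$$
The crepant pull-back of $(X,\Delta_g)$ is $(Y,\Gamma+\frac1mM)$. By (3.3.2),
$$A_{X,\Delta_g}(E)=A_m(E)-\tfrac1m\,v(M)\ge\Bigl(1-\frac1m\Bigr)\Bigl(1-\frac{4d}m\Bigr)A_X(E).$$
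For $m\gg0$ the right side is at least $A_X(E)/\gamma$. Together with step (2), this proves assertion (1).

**(5)** Let $X$ be projective, and take $\Delta$ as in assertion (1) with $1/(2\gamma)>\varepsilon$. By step (1) there is $\Delta'\ge0$ such that $-(K_X+\Delta')$ is $\mathbb Q$-Cartier and ample. Put $B=(1-s)\Delta+s\Delta'$ for a small rational $s>0$. Then $-(K_X+B)$ is ample. Comparing coefficients on a common log resolution shows that $(X,B)$ is $\varepsilon$-lc. $\square$

*Remark 3.4.* In the terminology of [HW, 4.6], the pair $(X,0)$ is strictly admissible. To see this, let $f\colon Y\to X$ be a projective log resolution of $(X,\Delta)$. We may choose it to carry an effective divisor $T$ such that $-T$ is $f$-ample and $T$ has simple normal crossings with the exceptional divisors and the strict transform of $\Delta$. For small rational $s>0$, the divisor $K_Y-f^*(K_X+\Delta)-sT$ then satisfies the four conditions listed there.

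## 4. Applications

**Corollary 4.1.** *Let $X$ be as in Theorem 3.3. Then $X_\mu$ is strongly F-regular for all closed points $\mu$ in a dense open subset of $\operatorname{Spec}S$. If $X$ is projective, the same holds for global F-regularity.*

*Proof.* Klt pairs have strongly F-regular general reductions [T]. Log Fano pairs have globally F-regular general reductions [SS, Theorem 5.1]. $\square$

Varieties of globally F-regular type are unbounded already in dimension two, since they include all projective toric surfaces. Diagonal splittings behave differently.

**Theorem 4.2.** *The normal projective varieties of dimension $n$ and of diagonally F-split type form a bounded family.*

*Proof.* Birkar [B, Theorem 1.1] proved the following for fixed $n$ and $\varepsilon>0$: the projective $n$-folds $X$ which admit an $\varepsilon$-lc pair $(X,B)$ with $-(K_X+B)$ nef and big form a bounded family. Apply Theorem 3.3(2) with $\varepsilon=1/3$. $\square$

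**Theorem 4.3.** *Let $X$ be as in Theorem 3.3, and let $x$ be a closed point of multiplicity $e$. For $\gamma$ and $\Delta$ as in Theorem 3.3(1), the normalized volume satisfies*
$$\widehat{\operatorname{vol}}(x,X,\Delta)\ge\frac{e}{(4\gamma)^n}.$$
*Consequently $e\le(4n)^n$.*

*Proof.* The normalized volume is the infimum of $A_{X,\Delta}(E)^n\operatorname{vol}(\operatorname{ord}_E)$ over the divisors $E$ with center $x$ [LiX]. Put $A=A_{X,\Delta}(E)$. By Theorem 3.3, for $s>0$,
$$\{h\in\mathcal O_{X,x}\mid\operatorname{ord}_E(h)\ge s\}\subseteq\mathfrak m_x^{\lceil s/(4\gamma A)\rceil}.$$
Comparing colengths as $s\to\infty$ gives $\operatorname{vol}(\operatorname{ord}_E)\ge e/(4\gamma A)^n$.

The normalized volume of a klt pair is at most $n^n$ [LiuX, Appendix A]. Letting $\gamma\to1$ gives the last assertion. $\square$

For toric varieties a single prime is enough.

**Theorem 4.4.** *Up to $GL_n(\mathbb Z)$, there are only finitely many complete fans in $\mathbb R^n$ whose toric variety is diagonally F-split in at least one characteristic.*

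*Proof.* Let $Q$ be the convex hull of the primitive ray generators. Let
$$Q^*=\{u\mid\langle u,w\rangle\ge-1\text{ for all }w\in Q\}.$$
For the divisor $E_w$ of a primitive vector $w$, we may take $\tau$ in 1.3 to be the invariant volume form. Then $H^0(-lK)$ is spanned by the characters in $lQ^*$. By (1.3.1),
$$A_X(E_w)=\max_{u\in Q^*}\bigl(-\langle u,w\rangle\bigr)=\min\{s\geq0\mid w\in sQ\}.$$
By Theorem 2.3 this is at least $1/2$. So the origin is the only point of $2\mathbb Z^n$ in the interior of $Q$.

By Lagarias and Ziegler [LZ], lattice polytopes with this property have bounded volume, and are therefore finite in number up to equivalence. Each has finitely many lattice points, and so arises from only finitely many fans. $\square$

## 5. Open Problems

**5.1.** Problem 5.3.1 of [HW] remains open without the diagonal hypothesis. In the affine case, the proof of Theorem 3.3 uses that hypothesis only through Theorem 2.3.

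**Problem 5.1.1.** Let $X$ be affine and of strongly F-regular type, and let $0\ne h\in H^0(\mathcal O_X)$. Is there a constant $C$, independent of $\mu$, such that $\operatorname{ord}_E(h)\le C\,A_{X_\mu}(E)$ for all $E$ over the general strongly F-regular reductions $X_\mu$? By steps (2)–(4) above, an affirmative answer implies that $X$ is of klt type.

**5.2.** Theorem 2.3 holds in each characteristic, and this suggests two questions which do not involve reduction.

**Problem 5.2.1.** Is the F-signature of a diagonally F-split variety bounded below by a positive constant depending only on $n$?

**Problem 5.2.2.** Do the diagonally F-split projective varieties of dimension $n$, in all characteristics together, form a bounded family over $\mathbb Z$? Theorem 4.4 gives an affirmative answer for toric varieties.
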